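\documentclass{amsart}
\usepackage{hyperref}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Ricci pinching and compactness]{Ricci pinching and compactness \\ of complete Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $(M^n,g)$ be a complete manifold of dimension $n \geq 4$ with non-negative Ricci curvature. The Hamilton--Ni conjecture asserts that if the Ricci tensor is uniformly pinched, then $M$ is compact or Ricci-flat. We prove this whenever the ratio of the largest to the smallest Ricci eigenvalue is bounded by a constant less than $\min\{ n-1, \, 9 - \frac{8}{n-1} \}$. Nothing is assumed about the Weyl tensor, the size of the curvature, or the growth of volume. The proof compares two integral identities for the Green's function of an operator built from the Schouten tensor. As further consequences we obtain the conjecture under the condition $Ric \geq \epsilon R g \geq 0$ for an explicit range of $\epsilon$, and a sharp compactness theorem in dimension four.
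\end{abstract}

\maketitle

\section{Introduction and statement of results}

An old question of Hamilton asks whether the Bonnet--Myers theorem has a scale-invariant version. Suppose that a complete, connected manifold $(M^n,g)$ satisfies
\begin{align} \label{pinch}
Ric \geq \epsilon R \, g \geq 0
\end{align}
for some $\epsilon > 0$, where $R$ is the scalar curvature. In dimension three Hamilton conjectured that $M$ is then compact or flat (\cite{CLN}, Conjecture 3.39). After the work of Chen--Zhu \cite{CZ} and Lott \cite{Lott}, this was proved by Deruelle--Schulze--Simon \cite{DSS1} and Lee--Topping \cite{LT1}. Proofs of special cases that avoid the Ricci flow can be found in \cite{HK}, \cite{BMOP}, \cite{CXZ}.

For $n \geq 4$ the corresponding statement is the \emph{Hamilton--Ni conjecture}: (\ref{pinch}) implies that $M$ is compact or Ricci-flat (see \cite{Ni1}, \cite{Ni2}, \cite{DJ}). The Ricci tensor no longer controls the curvature, and the known results assume more than (\ref{pinch}). One line of work pinches the full curvature tensor (\cite{CZ}, \cite{NW}, \cite{BS}, \cite{LT2}, \cite{DSS2}). It culminates in the theorem of Deruelle--Lee--Schulze--Simon--Topping \cite{DLSST} that PIC1 pinched manifolds are flat or compact. Another assumes that $g$ is K\"ahler, where the conjecture was recently proved by Deng--Ji \cite{DJ}, following Liu--Ni \cite{LN} and Yin \cite{Yin}. Ancient Ricci flows are studied in \cite{DWZ}. For general metrics, the only value of $\epsilon$ for which we have found the conjecture in the literature is $\epsilon = 1/n$, where it follows from Schur's lemma.

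In this article we prove the conjecture in every dimension for an explicit range of pinching constants, with no other hypothesis. For instance, if $n \geq 10$ it suffices that the largest eigenvalue of the Ricci tensor be at most eight times the smallest. We do not prove it for all $\epsilon > 0$; see Remark \ref{RmkLimits}.

From now on $(M^n,g)$ is smooth, complete, connected and without boundary, and $n \geq 4$. We write $\rho_{\min}$ and $\rho_{\max}$ for the extreme eigenvalues of $Ric$. We normalize the Schouten tensor and its trace by
\begin{align*}
A = Ric - \frac{R}{2(n-1)} \, g, \qquad J = \tr A = \frac{n-2}{2(n-1)} \, R,
\end{align*}
so that
\begin{align} \label{sigma2}
2 \sigma_2(A) = (\tr A)^2 - |A|^2 = \frac{n}{4(n-1)} R^2 - |Ric|^2 .
\end{align}
Given $b > 0$, let
\begin{align} \label{betadef}
\beta = 2b - \frac{3(n-4)}{n-1} \, b^2, \qquad \ell_b(A) = (1-b) \tr A - (1+2b) \lambda_{\min}(A),
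\end{align}
where $\lambda_{\min}$ is the smallest eigenvalue. When $\beta > 0$ we define a set of symmetric $n \times n$ matrices by
\begin{align} \label{Udef}
\cU_b = \Big\{ A \ : \ \tr A > 0, \ \ \sigma_2(A) > 0, \ \ \ell_b(A) < \sqrt{ 2 \beta \, \sigma_2(A) } \Big\}.
\end{align}
The function $\ell_b$ is convex, and $\sqrt{\sigma_2}$ is concave on the round cone $\{ \tr A > 0, \ \sigma_2 > 0 \}$. Hence $\cU_b$ is an open, convex, $O(n)$-invariant cone. All of our results come from the following criterion:

\begin{theorem} \label{Thm1}
Let $(M^n,g)$ be complete and satisfy (\ref{pinch}) for some $\epsilon > 0$. Suppose there are $b > 0$ with $\beta > 0$, and a compact set $\cK \subset \cU_b$, such that $A/J \in \cK$ at every point where $R > 0$. Then $M$ is compact or Ricci-flat.
\end{theorem}

Different choices of $b$ give different pinching theorems. The first concerns the ratio of the eigenvalues, and its constant does not deteriorate as $n \to \infty$:

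\begin{theorem} \label{Thm2}
Let $(M^n,g)$ be complete with $Ric \geq 0$, and let
\begin{align*}
\Lambda_n = \begin{cases} n-1, & 4 \leq n \leq 9, \\[2pt] 9 - \dfrac{8}{n-1}, & n \geq 10. \end{cases}
\end{align*}
If $\rho_{\max} \leq \Lambda \rho_{\min}$ on $M$ for a constant $1 \leq \Lambda < \Lambda_n$, then $M$ is compact or Ricci-flat.
\end{theorem}

The second is stated in terms of Hamilton's constant:

\begin{theorem} \label{Thm3}
Let $(M^n,g)$ be complete, and let
\begin{align*}
\epsilon_n = \begin{cases} \dfrac{1}{2(n-1)}, & 4 \leq n \leq 10, \\[8pt] \dfrac{1}{n + 2 + 2\sqrt{n-1}}, & n \geq 11. \end{cases}
\end{align*}
If (\ref{pinch}) holds with $\epsilon > \epsilon_n$, then $M$ is compact or Ricci-flat.
\end{theorem}

Thus, up to dimension ten, the conjecture holds whenever the Schouten tensor is positively pinched, however weakly. In dimension four the criterion covers every uniform pinching of $\sigma_2(A)$:

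\begin{theorem} \label{Thm4}
Let $(M^4,g)$ be complete with $R \geq 0$, and let $E$ be the trace-free Ricci tensor. If
\begin{align} \label{E4}
|E|^2 \leq \left( \frac{1}{12} - \delta \right) R^2
\end{align}
for some $\delta \in (0,\frac{1}{12})$, then $M$ is compact or Ricci-flat.
\end{theorem}

The constant $\frac{1}{12}$ is sharp, since $|E|^2 = \frac{1}{12} R^2$ on the cylinder $\mathbb{R} \times S^3$. In all four theorems, the Eguchi--Hanson metric and its products with Euclidean space show that `Ricci-flat' cannot be replaced by `flat'.

\begin{corollary} \label{Cor1}
Let $(M^n,g)$ satisfy the assumptions of one of Theorems \ref{Thm1}--\ref{Thm4}. \vskip.05in

\noindent $(i)$ If $R > 0$ at some point, then $M$ is compact and $\pi_1(M)$ is finite. \vskip.05in

\noindent $(ii)$ If $g$ is a steady or expanding gradient Ricci soliton, then it is Ricci-flat.
\end{corollary}

\begin{remark} \label{RmkLimits}
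The values $\Lambda = n-1$ and $\epsilon = \frac{1}{2(n-1)}$ are those at which pinched ends appear. On $[1,\infty) \times T^{n-1}$ consider $dr^2 + r^{2a} g_{flat}$, with $0 < a < \frac{1}{n-1}$. The Ricci eigenvalues are $(n-1)a(1-a) r^{-2}$ in the radial direction and $a(1 - (n-1)a) r^{-2}$ along the torus. As $a \to 0$,
\begin{align*}
\frac{\rho_{\max}}{\rho_{\min}} \searrow n-1, \qquad \frac{\rho_{\min}}{R} \nearrow \frac{1}{2(n-1)}.
\end{align*}
So no argument that sees only an end can improve $\Lambda_n$ for $n \leq 9$, or $\epsilon_n$ for $n \leq 10$. We do not claim that these ends can be filled in, or that $\Lambda_n$ and $\epsilon_n$ are optimal for manifolds without boundary.
\end{remark}

Our method is adapted from the work of Gursky--Malchiodi \cite{GM} on the mass of Einstein four-manifolds. They blow up the Einstein metric by the Green's function $G$ of the conformal laplacian, and contract the Schouten tensor of the new metric, which is divergence-free, with $\nabla G$. The resulting vector field has non-negative divergence. Integrating it against functions of $G$ turns a flux into an integral over the manifold, and this gives their formula for the mass. Related identities for harmonic Green's functions are due to Colding \cite{Col}.

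In \cite{GM} the Schouten tensor is a multiple of the trace-free Hessian of $G$, so one vector field carries both the Bianchi identity and the Bochner formula. Here there are two vector fields. The first is $T(\nabla G)$, where
\begin{align} \label{Tdef}
T = J g - A = \frac{1}{2} R g - Ric
\end{align}
is the Einstein tensor, up to sign. Its flux forces $\int T(\nabla G, \nabla G)/G$ to diverge logarithmically. The second comes from the Bochner formula, and shows that $\int Ric(\nabla G,\nabla G)/G$ is finite. Under (\ref{pinch}) these two statements are incompatible. To give both divergences a useful sign, we take $G$ to be a regularized Green's function of a Bellman operator associated with $\cK$.

The construction of $G$ is the classical contraction argument of Cordes \cite{Cor} and Campanato \cite{Cam}: the inequality $\sigma_2(A) > 0$ is exactly the Cordes condition for $T^{ij} \nabla_i \nabla_j$. The same threshold occurs in the almost-Schur lemma of De Lellis--Topping \cite{DT} (see also \cite{GW}), where the Bianchi identity is played against the Bochner formula on closed manifolds. Bellman equations were used for the K\"ahler pinching problem in \cite{Yin}.

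\subsection{Organization of the paper}
In Section \ref{SecG} we construct the Green's function and estimate the flux of $T(\nabla G)$. Section \ref{SecGrad} contains an integral gradient estimate, which is where the cone $\cU_b$ enters. The two are combined in Section \ref{SecThm1} to prove Theorem \ref{Thm1}. The remaining results are deduced from it by algebra in Sections \ref{SecThm2} and \ref{SecThm3}.

\section{The Green's function} \label{SecG}

In Sections \ref{SecG}--\ref{SecThm1} we assume that $(M^n,g)$ satisfies the hypotheses of Theorem \ref{Thm1}, that $M$ is non-compact, and that $R \not\equiv 0$. The goal is a contradiction. \medskip

\noindent {\bf Note:} Symmetric two-tensors are identified with matrices by means of orthonormal frames, and $g$ also denotes the identity matrix. Integrals are over $M$ with respect to $dv_g$, and $\| \cdot \|$ is the $L^2$-norm. \medskip

It is convenient to enlarge $\cK$ first.

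\begin{lemma} \label{KLemma}
We may assume that $\cK$ is $O(n)$-invariant, consists of matrices of trace one, and contains both $g/n$ and a matrix $A_*$ with $\ell_b(A_*) > 0$.
\end{lemma}

\begin{proof}
We may discard the elements of $\cK$ whose trace is not one, and take the $O(n)$-orbit of the rest. This set is non-empty because $R \not\equiv 0$. Averaging an orbit and using the convexity of $\cU_b$, we see that $g/n \in \cU_b$.

Let $\nu$ be a unit vector and $A_r = g - r \, \nu \otimes \nu$ for $0 \leq r \leq n/2$. Then
\begin{align*}
2 \sigma_2(A_r) = (n-1)(n-2r), \qquad \ell_b(A_{n/2}) = n - 1 + \tfrac{1}{2}(n-4) b > 0.
\end{align*}
Hence $\ell_b(A_r) - \sqrt{2 \beta \sigma_2(A_r)}$ is negative at $r = 0$ and positive at $r = n/2$. Its first zero $r_0$ satisfies $r_0 < n/2$, so $\ell_b(A_{r_0}) > 0$. For $r$ slightly less than $r_0$, the matrix $A_* = A_r/\tr A_r$ lies in $\cU_b$ and has $\ell_b(A_*) > 0$. We add $g/n$ and the orbit of $A_*$ to $\cK$.
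\end{proof}

For $B \in \cK$ we have $1 - |B|^2 = 2 \sigma_2(B) > 0$, so
\begin{align*}
\kappa := \max_{B \in \cK} |B| < 1.
\end{align*}
Let $\widehat{A} = A/J$ where $R > 0$, and $\widehat{A} = g/n$ elsewhere. Since $Ric$ vanishes wherever $R$ does, $T = J ( g - \widehat{A} )$ on all of $M$. The contracted Bianchi identity, the bound $|\widehat{A}| < 1$, and (\ref{pinch}) give
\begin{align} \label{Tprop}
\dvg T = 0, \qquad 0 \leq T \leq \frac{1}{2} R g \leq \frac{1}{2\epsilon} Ric.
\end{align}

For a symmetric matrix $K$ define
\begin{align} \label{Fdef}
\cF(K) = \max_{B \in \cK} \, \langle g - B, K \rangle.
\end{align}
The function $\cF(K) - \tr K$ is $\kappa$-Lipschitz. Taking $B = g/n$ and $B = \widehat{A}$ in (\ref{Fdef}), we obtain
\begin{align} \label{Fprop}
\frac{n-1}{n} \tr K \leq \cF(K), \qquad \langle T, K \rangle \leq J \, \cF(K).
\end{align}

\subsection{Existence}

Let $\cD \subset L^2(M)$ be the domain of the self-adjoint laplacian (see \cite{Str}), with the graph norm $\| \phi \| + \| \Delta \phi \|$.

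\begin{lemma} \label{DLemma}
Each $\phi \in \cD$ is a limit in the graph norm of functions $\phi_j \in C_c^{\infty}(M)$, which can be taken non-negative if $\phi \geq 0$. Moreover,
\begin{align} \label{Boch}
\int |\nabla^2 \phi|^2 + \int Ric(\nabla \phi, \nabla \phi) = \int (\Delta \phi)^2,
\end{align}
and $\nabla^2 \phi_j \to \nabla^2 \phi$ and $R^{1/2} \nabla \phi_j \to R^{1/2} \nabla \phi$ in $L^2$.
\end{lemma}

\begin{proof}
The functions $e^{t\Delta} \phi$ are smooth, are non-negative if $\phi$ is, and converge to $\phi$ in the graph norm as $t \to 0$. So we may assume $\phi$ is smooth. Since $Ric \geq 0$, Theorem 6.33 of \cite{CC} provides $\chi_j \in C_c^{\infty}(M)$ with $0 \leq \chi_j \leq 1$, equal to one on the ball of radius $j$ about a fixed point, and with $|\nabla \chi_j| + |\Delta \chi_j| \leq C(n)/j$. As $\nabla \phi \in L^2$, it follows that $\chi_j \phi \to \phi$ in the graph norm.

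For compactly supported smooth functions (\ref{Boch}) is the integrated Bochner formula. Both terms on its left are non-negative. Applying it to $\phi_j - \phi_k$ and using (\ref{pinch}) gives the stated convergence, and then (\ref{Boch}) follows for $\phi$.
\end{proof}

\begin{proposition} \label{ExProp}
Let $N(x,K)$ be measurable in $x$ and $\kappa$-Lipschitz in $K$, with $N(x,0) = 0$. For $f \in L^2(M)$ and $\mu > 0$ there is a unique $\phi_{\mu} \in \cD$ such that
\begin{align} \label{Neq}
\mu \phi_{\mu} - \Delta \phi_{\mu} - N(x, \nabla^2 \phi_{\mu}) = f
\end{align}
almost everywhere. It satisfies
\begin{align} \label{Nest}
\| \Delta \phi_{\mu} \| \leq \frac{\| f \|}{1 - \kappa}, \qquad \lim_{\mu \to 0} \| \mu \phi_{\mu} \| = 0.
\end{align}
\end{proposition}

\begin{proof}
For $h \in L^2$ let $H_{\mu} h = \nabla^2 (\mu - \Delta)^{-1} h$. By (\ref{Boch}) and the spectral theorem,
\begin{align*}
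\| H_{\mu} h \| \leq \| \Delta (\mu - \Delta)^{-1} h \| \leq \| h \|.
\end{align*}
In terms of $h = (\mu - \Delta) \phi$, equation (\ref{Neq}) reads
\begin{align} \label{fix}
h = f + N(x, H_{\mu} h).
\end{align}
The right-hand side is a contraction of $L^2$ with constant $\kappa$. So there is a unique solution $h_{\mu}$, and $\| h_{\mu} \| \leq \| f \|/(1-\kappa)$. This gives existence, uniqueness, and the first estimate in (\ref{Nest}).

A function in the kernel of $\Delta$ on $\cD$ is constant. It must vanish, because a complete non-compact manifold with $Ric \geq 0$ has infinite volume \cite{Yau}. By the spectral theorem, $\mu (\mu - \Delta)^{-1} \to 0$ strongly as $\mu \to 0$. By (\ref{Boch}),
\begin{align*}
\| H_{\mu} h - H_{\mu'} h \| \leq \| \mu (\mu - \Delta)^{-1} h - \mu' (\mu' - \Delta)^{-1} h \|,
\end{align*}
so $H_{\mu}$ converges strongly to an operator $H_0$ of norm at most one. Let $h_0$ be the solution of (\ref{fix}) with $H_0$ in place of $H_{\mu}$. Subtracting the two equations,
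\begin{align*}
(1 - \kappa) \| h_{\mu} - h_0 \| \leq \kappa \| (H_{\mu} - H_0) h_0 \| \to 0.
\end{align*}
Therefore
\begin{align*}
\| \mu \phi_{\mu} \| = \| \mu (\mu - \Delta)^{-1} h_{\mu} \| \leq \| h_{\mu} - h_0 \| + \| \mu (\mu - \Delta)^{-1} h_0 \| \to 0.
\end{align*}
\end{proof}

Fix a point $p$ with $R(p) > 0$, and a function $f \in C_c^{\infty}(M)$ with $f \geq 0$ and $f(p) > 0$. For $0 < \mu \leq 1$, we apply Proposition \ref{ExProp} with $N(x,K) = \cF(K) - \tr K$ to obtain $G = G_{\mu} \in \cD$ with
\begin{align} \label{Geq}
\cF( \nabla^2 G ) = \mu G - f.
\end{align}
This is our Green's function. The source $f$ takes the place of a Dirac mass at $p$, and the parameter $\mu$ makes it unnecessary to know whether $M$ is parabolic.

\begin{lemma} \label{PosLemma}
There is a smooth function $G_* > 0$, independent of $\mu$, such that $G_{\mu} \geq G_*$ for all $0 < \mu \leq 1$.
\end{lemma}

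\begin{proof}
By (\ref{Fprop}) and (\ref{Geq}), $\mu G - \frac{n-1}{n} \Delta G \geq f \geq 0$. The resolvent of the laplacian preserves positivity, so $G \geq 0$. Then $G - \frac{n-1}{n} \Delta G \geq f$, and hence
\begin{align*}
G \geq G_* := \Big( 1 - \frac{n-1}{n} \Delta \Big)^{-1} f.
\end{align*}
The function $G_*$ is smooth by elliptic regularity, and positive by the strong maximum principle.
\end{proof}

\subsection{The flux of the Einstein tensor}

We have not assumed any bound on the curvature. The control we need at infinity comes from an inequality of Rellich type.

\begin{proposition} \label{RelProp}
For every $\eta \in \cD$,
\begin{align} \label{Rel}
\| J \eta \| \leq \frac{1}{2 \epsilon (1 - \kappa)} \, \| \Delta \eta \|.
\end{align}
\end{proposition}

\begin{proof}
By Lemma \ref{DLemma} and Fatou's lemma we may assume $\eta \in C_c^{\infty}(M)$. Proposition \ref{ExProp}, with $N(x,K) = - \langle \widehat{A}(x), K \rangle$, gives $\phi = \phi_{\mu} \in \cD$ such that
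\begin{align*}
\mu \phi - \langle g - \widehat{A}, \nabla^2 \phi \rangle = J \eta.
\end{align*}
Multiply by $J \eta$ and integrate. Since $T = J(g - \widehat{A})$ is smooth and divergence-free,
\begin{align*}
\| J \eta \|^2 = \int \mu \phi \, J \eta + \int T( \nabla \phi, \nabla \eta ).
\end{align*}
By (\ref{Tprop}), the Cauchy--Schwarz inequality, (\ref{Boch}) and (\ref{Nest}),
\begin{align*}
\int T( \nabla \phi, \nabla \eta ) \leq \frac{1}{2\epsilon} \| \Delta \phi \| \, \| \Delta \eta \| \leq \frac{1}{2 \epsilon (1-\kappa)} \| J \eta \| \, \| \Delta \eta \|.
\end{align*}
As $\mu \to 0$ we have $\| \mu \phi \| \to 0$, and (\ref{Rel}) follows.
\end{proof}

\begin{proposition} \label{FluxProp}
For all $s > 0$ and $0 < \mu \leq 1$,
\begin{align} \label{flux}
\int \frac{ T(\nabla G, \nabla G) }{G + s} \geq \int J f \log \Big( 1 + \frac{G_*}{s} \Big) - \frac{ \| f \| \, \| \mu G \| }{2 \epsilon (1-\kappa)^2 s}.
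\end{align}
\end{proposition}

\begin{proof}
Let $v \in C_c^{\infty}(M)$ be non-negative. Integrating the divergence of the vector field $\log(1 + v/s) \, T(\nabla v)$, we find
\begin{align} \label{flux1}
\int \frac{ T(\nabla v, \nabla v) }{v + s} = - \int J \log \Big( 1 + \frac{v}{s} \Big) \langle g - \widehat{A}, \nabla^2 v \rangle.
\end{align}
Choose such functions $v_j$ converging to $G$ in the graph norm and almost everywhere. The left-hand side of (\ref{flux1}) converges by Lemma \ref{DLemma} and (\ref{Tprop}). For the right-hand side, note that $\nabla^2 v_j \to \nabla^2 G$ in $L^2$, and that by (\ref{Rel})
\begin{align*}
\Big\| J \log \Big( 1 + \frac{v_j}{s} \Big) - J \log \Big( 1 + \frac{G}{s} \Big) \Big\| \leq \frac{1}{s} \| J (v_j - G) \| \to 0.
\end{align*}
So (\ref{flux1}) holds with $v = G$. Using (\ref{Fprop}) and (\ref{Geq}), then Lemma \ref{PosLemma} and the inequality $\log(1+x) \leq x$, we get
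\begin{align*}
\int \frac{ T(\nabla G, \nabla G) }{G + s} &\geq \int J ( f - \mu G ) \log \Big( 1 + \frac{G}{s} \Big) \\
&\geq \int J f \log \Big( 1 + \frac{G_*}{s} \Big) - \frac{1}{s} \| \mu G \| \, \| J G \|.
\end{align*}
Finally, $\| J G \|$ is estimated by (\ref{Rel}) and (\ref{Nest}).
\end{proof}

\section{A gradient estimate} \label{SecGrad}

For a smooth function $u > 0$ let
\begin{align} \label{Xdef}
X = \frac{ \nabla^2 u ( \nabla u ) - (\Delta u) \nabla u }{u} - b \, \frac{ |\nabla u|^2 }{u^2} \nabla u.
\end{align}
Vector fields of this kind go back to Obata and to Gidas--Spruck \cite{GS}. For a symmetric matrix $K$ and a vector $w$ let
\begin{align} \label{Qdef}
Q(K,w) = |K|^2 - (\tr K)^2 - (1+2b) K(w,w) + (1-b) (\tr K) |w|^2 + 2b |w|^4.
\end{align}

\begin{proposition} \label{GradProp}
$(i)$ For every smooth $u > 0$,
\begin{align} \label{divX}
u \dvg X = Q \big( \nabla^2 u, \, u^{-1/2} \nabla u \big) + Ric(\nabla u, \nabla u).
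\end{align}

\noindent $(ii)$ There is a constant $C_0 = C_0(n,b,\cK)$ such that, for all $s > 0$ and all non-negative $v \in \cD$,
\begin{align} \label{grad}
\int \frac{|\nabla v|^4}{(v+s)^3} + \int \frac{ Ric(\nabla v, \nabla v) }{v+s} \leq C_0 \int \frac{ \cF(\nabla^2 v)^2 }{v+s}.
\end{align}
\end{proposition}

\begin{proof}
$(i)$ By the Bochner formula,
\begin{align*}
\dvg \big( \nabla^2 u (\nabla u) - (\Delta u) \nabla u \big) = |\nabla^2 u|^2 - (\Delta u)^2 + Ric(\nabla u, \nabla u).
\end{align*}
Therefore
\begin{align*}
\dvg X &= u^{-1} \big( |\nabla^2 u|^2 - (\Delta u)^2 + Ric(\nabla u, \nabla u) \big) - u^{-2} \big( \nabla^2 u(\nabla u, \nabla u) - |\nabla u|^2 \Delta u \big) \\
& \quad - b u^{-2} \big( 2 \nabla^2 u(\nabla u, \nabla u) + |\nabla u|^2 \Delta u \big) + 2b u^{-3} |\nabla u|^4,
\end{align*}
which is (\ref{divX}). \smallskip

$(ii)$ The main point is that $Q$ is positive along solutions of $\cF = 0$:

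\begin{lemma} \label{QLemma}
If $\cF(K) = 0$ and $(K,w) \neq (0,0)$, then $Q(K,w) > 0$.
\end{lemma}

\begin{proof}
On the space of symmetric matrices consider the bilinear form
\begin{align*}
q(K,K') = \langle K, K' \rangle - (\tr K)(\tr K'),
\end{align*}
and write $q(K) = q(K,K)$. It is positive on trace-free matrices, which are $q$-orthogonal to $g$, and $q(g) < 0$. So $q$ is Lorentzian. Each $B \in \cK$ is timelike, with
\begin{align*}
q(B) = -2 \sigma_2(B), \qquad \langle g - B, K \rangle = - q(B,K).
\end{align*}

Suppose first that $w = 0$. Since $\cF(K) = 0$, the matrix $K \neq 0$ is $q$-orthogonal to some $B \in \cK$. Hence it is spacelike, and $Q(K,0) = q(K) > 0$.

If $w \neq 0$, we may assume $|w| = 1$ by the scaling $(K,w) \mapsto (c^2 K, c w)$. Let
\begin{align*}
L = (1-b) g - (1+2b) \, w \otimes w, \qquad K_0 = - \frac{1}{2} \Big( L - \frac{\tr L}{n-1} \, g \Big).
\end{align*}
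Then $Q(K,w) = q(K) + \langle L, K \rangle + 2b$, and $q(K_0, \cdot) = - \frac{1}{2} \langle L, \cdot \rangle$. The eigenvalues of $L$ are $-3b$ with multiplicity one and $1-b$ with multiplicity $n-1$, so
\begin{align*}
4 q(K_0) = |L|^2 - \frac{(\tr L)^2}{n-1} = 6b + \frac{3(n-4)}{n-1} b^2 = 8b - \beta.
\end{align*}
Setting $Z = K - K_0$ and completing the square, we obtain
\begin{align} \label{square}
Q(K,w) = q(Z) + \frac{\beta}{4}.
\end{align}
Also, for $B \in \cK$,
\begin{align} \label{pair}
2 \langle g - B, K \rangle = \langle L, B \rangle - 2 q(B,Z).
\end{align}
By the definition of $\ell_b$ we have $\langle L, B \rangle \leq \ell_b(B)$, with equality when $w$ is an eigenvector for $\lambda_{\min}(B)$.

Assume now that $Q(K,w) \leq 0$. By (\ref{square}), $Z$ is timelike with $q(Z) \leq -\beta/4$. For every $B \in \cK$, the reverse Cauchy--Schwarz inequality then shows that $-q(B,Z)$ has the sign of $\tr Z$, and that
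\begin{align*}
2 | q(B,Z) | \geq \sqrt{ 2 \beta \sigma_2(B) }.
\end{align*}
If $\tr Z < 0$, then (\ref{pair}) and the inclusion $\cK \subset \cU_b$ give
\begin{align*}
2 \langle g - B, K \rangle \leq \ell_b(B) - \sqrt{ 2 \beta \sigma_2(B) } < 0
\end{align*}
for all $B \in \cK$, so $\cF(K) < 0$. If $\tr Z > 0$, let $B \in \cK$ be a rotation of the matrix $A_*$ of Lemma \ref{KLemma} for which $w$ is an eigenvector for $\lambda_{\min}(B)$. Then (\ref{pair}) gives
\begin{align*}
2 \langle g - B, K \rangle \geq \ell_b(A_*) + \sqrt{ 2 \beta \sigma_2(A_*) } > 0,
\end{align*}
so $\cF(K) > 0$. Both cases contradict $\cF(K) = 0$.
\end{proof}

\begin{claim} \label{QClaim}
There are constants $m > 0$ and $0 < c_0 \leq 1$ such that, for all $(K,w)$,
\begin{align} \label{Qbound}
Q(K,w) + m \, \cF(K)^2 \geq c_0 |w|^4.
\end{align}
\end{claim}

\begin{proof}
All terms are continuous and have the same homogeneity under $(K,w) \mapsto (c^2 K, c w)$. So it is enough to work on the compact set $\{ |K|^2 + |w|^4 = 1 \}$. Its closed subsets $\{ Q + m \cF^2 \leq 0 \}$ decrease as $m$ increases, and by Lemma \ref{QLemma} their intersection is empty. Hence one of them is empty, and for this $m$ the function $Q + m \cF^2$ has a positive minimum.
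\end{proof}

Now let $v \in C_c^{\infty}(M)$ be non-negative and take $u = v + s$. Then $X$ has compact support, so $\int \dvg X = 0$. By (\ref{divX}) and (\ref{Qbound}),
\begin{align*}
c_0 \int \frac{|\nabla v|^4}{(v+s)^3} + \int \frac{ Ric(\nabla v, \nabla v) }{v+s} \leq m \int \frac{ \cF(\nabla^2 v)^2 }{v+s},
\end{align*}
which gives (\ref{grad}) with $C_0 = m/c_0$.

For a non-negative $v \in \cD$, take non-negative approximations $v_j$ as in Lemma \ref{DLemma}. After passing to a subsequence, $v_j$ and $\nabla v_j$ converge almost everywhere. Since $\cF$ is Lipschitz, $\cF(\nabla^2 v_j) \to \cF(\nabla^2 v)$ in $L^2$. As $(v_j + s)^{-1} \leq 1/s$, the right-hand side of (\ref{grad}) converges. On the left we apply Fatou's lemma.
\end{proof}

\section{The proof of Theorem \ref{Thm1}} \label{SecThm1}

\begin{proof}
Suppose that $M$ is non-compact and $R \not\equiv 0$, and let $G = G_{\mu}$ be the solution of (\ref{Geq}). By (\ref{Tprop}), Proposition \ref{GradProp} and Lemma \ref{PosLemma},
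\begin{align} \label{upper} \begin{split}
\int \frac{ T(\nabla G, \nabla G) }{G+s} &\leq \frac{1}{2\epsilon} \int \frac{ Ric(\nabla G, \nabla G) }{G+s} \\
&\leq \frac{C_0}{2\epsilon} \int \frac{ (\mu G - f)^2 }{G+s} \\
&\leq \frac{C_0}{\epsilon} \int \frac{f^2}{G_*} + \frac{C_0}{\epsilon s} \| \mu G \|^2.
\end{split}
\end{align}
Comparing with Proposition \ref{FluxProp}, we have
\begin{align*}
\int J f \log \Big( 1 + \frac{G_*}{s} \Big) \leq \frac{C_0}{\epsilon} \int \frac{f^2}{G_*} + \frac{C_0}{\epsilon s} \| \mu G \|^2 + \frac{ \| f \| \, \| \mu G \| }{2 \epsilon (1-\kappa)^2 s}.
\end{align*}
Fix $s$ and let $\mu \to 0$. By (\ref{Nest}) the last two terms tend to zero, and so
\begin{align} \label{final}
\int J f \log \Big(  1 + \frac{G_*}{s} \Big) \leq \frac{C_0}{\epsilon} \int \frac{f^2}{G_*} \qquad \text{for all } s > 0.
\end{align}
The right-hand side is finite, because $f$ has compact support and $G_*$ is continuous and positive. It does not depend on $s$. On the other hand, $J f \geq 0$ on $M$ and $J f > 0$ near $p$, so the left-hand side tends to infinity as $s \to 0$. This is a contradiction.

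Hence either $M$ is compact or $R \equiv 0$. In the second case $Ric \equiv 0$, since $Ric \geq 0$.
\end{proof}

\section{The proof of Theorem \ref{Thm2}} \label{SecThm2}

When $A$ is the Schouten tensor, (\ref{betadef}) can be written as
\begin{align} \label{ellRic}
\ell_b(A) = \frac{ n - 1 - (n-4) b }{2(n-1)} \, R - (1+2b) \rho_{\min}.
\end{align}

\begin{proof}
The hypothesis implies (\ref{pinch}) with $\epsilon = 1/(n\Lambda)$. At a point where $R > 0$ we may scale so that $\rho_{\min} = 1$. The symmetric matrices with $\rho_{\min} = 1$ and $\rho_{\max} \leq \Lambda$ form a compact set. By Theorem \ref{Thm1}, it is enough to find one $b$ such that all their Schouten tensors lie in $\cU_b$.

The eigenvalues $\rho_i$ of such a matrix satisfy $R = \sum \rho_i \geq n$ and $\sum (\rho_i - 1)(\Lambda - \rho_i) \geq 0$. The latter says that $|Ric|^2 \leq (\Lambda + 1) R - n \Lambda$. By (\ref{sigma2}),
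\begin{align} \label{BD}
2 \sigma_2(A) \geq P(R) + (\Lambda_n - \Lambda)(R - n),
\end{align}
where
\begin{align*}
P(R) = \frac{n}{4(n-1)} R^2 - (\Lambda_n + 1) R + n \Lambda_n.
\end{align*}

If $4 \leq n \leq 9$, take $b = 1$. Then $\beta = \frac{10-n}{n-1} > 0$, and
\begin{align*}
P(R) = \frac{n}{4(n-1)} (R - 2n + 2)^2, \qquad \ell_b(A) = \frac{3}{2(n-1)} (R - 2n + 2).
\end{align*}
Consequently,
\begin{align} \label{low}
\beta P(R) - \ell_b(A)^2 = \frac{9-n}{4(n-1)} (R - 2n + 2)^2 \geq 0.
\end{align}

If $n \geq 10$, take $b = \frac{n-1}{2(n-5)}$. Then
\begin{align*}
\beta = \frac{(n-1)(n-8)}{4(n-5)^2} > 0, \qquad \ell_b(A) = \frac{ (n-6) R - 8(n-3) }{4(n-5)}.
\end{align*}
Since $(n-1) \Lambda_n = 9n - 17$,
\begin{align} \label{high} \begin{split}
16 (n-5)^2 \big( \beta P(R) - \ell_b(A)^2 \big) &= (n-8) \big( n R^2 - 8 (5n-9) R + 4n (9n-17) \big) \\
& \qquad - \big( (n-6) R - 8(n-3) \big)^2 \\
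&= 4 (n-9) (R - 3n + 4)^2 \geq 0.
\end{split}
\end{align}

In both cases, if $R > n$ then (\ref{BD}) gives $2 \beta \sigma_2(A) > \ell_b(A)^2$, so $A \in \cU_b$. If $R = n$, then $A$ is a positive multiple of $g$ and $\sigma_2(A) > 0$. For $n \leq 9$ we then have $\ell_b(A) < 0$, while for $n \geq 10$ the inequality (\ref{high}) is strict. Again $A \in \cU_b$.
\end{proof}

\section{The proofs of Theorems \ref{Thm3} and \ref{Thm4} and of the corollary} \label{SecThm3}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Decreasing $\epsilon$ if necessary, we may assume $\epsilon_n < \epsilon < 1/n$. The symmetric matrices with $R = 1$ and $Ric \geq \epsilon g$ form the convex hull of the matrices $\epsilon g + (1 - n\epsilon) \, \xi \otimes \xi$ with $|\xi| = 1$, and this hull is compact. Since $\cU_b$ is a convex, $O(n)$-invariant cone, it suffices to find $b$ such that
\begin{align*}
A = \xi \otimes \xi + a g \in \cU_b, \qquad \text{where } a = \frac{ \epsilon - \frac{1}{2(n-1)} }{1 - n \epsilon} > 0.
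\end{align*}

We first note that
\begin{align} \label{abound}
4(n-1) a + 3 > \sqrt{n-1}.
\end{align}
For $n \leq 10$ this is clear. For $n \geq 11$, write $k = \sqrt{n-1}$. Then $a$ is increasing in $\epsilon$, and at $\epsilon = \epsilon_n = (k^2 + 2k + 3)^{-1}$ it equals $(k-3)/(4k^2)$. This proves (\ref{abound}).

Let
\begin{align*}
S = 2 \sigma_2(A) = 2(n-1) a + n(n-1) a^2 > 0, \qquad c = \frac{3(n-4)}{n-1} \geq 0,
\end{align*}
and let $\alpha_0 = 1 + (n-1) a$ and $\alpha_1 = 1 + (n+2) a$. Then $\ell_b(A) = \alpha_0 - \alpha_1 b$, so
\begin{align*}
\beta S - \ell_b(A)^2 = - ( \alpha_1^2 + c S ) \, b^2 + 2 ( S + \alpha_0 \alpha_1 ) \, b - \alpha_0^2.
\end{align*}
We choose $b = (S + \alpha_0 \alpha_1)/(\alpha_1^2 + c S) > 0$, for which
\begin{align*}
\beta S - \ell_b(A)^2 = \frac{ S \, ( S + 2 \alpha_0 \alpha_1 - c \alpha_0^2 ) }{ \alpha_1^2 + c S }.
\end{align*}
Expanding in $a$ and using (\ref{abound}),
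\begin{align*}
S + 2 \alpha_0 \alpha_1 - c \alpha_0^2 = \frac{10-n}{n-1} + 24 a + 16 (n-1) a^2 = \frac{ \big( 4(n-1) a + 3 \big)^2 }{n-1} - 1 > 0.
\end{align*}
Hence $\beta S > \ell_b(A)^2$. In particular $\beta > 0$ and $A \in \cU_b$, so Theorem \ref{Thm1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm4}]
Write (\ref{E4}) as $|E| \leq \theta R / \sqrt{12}$, with $\theta < 1$. In dimension four the eigenvalues of a trace-free symmetric matrix $E$ are at most $\frac{\sqrt{3}}{2} |E|$ in absolute value. Therefore (\ref{pinch}) holds with $\epsilon = (1 - \theta)/4$.

Take $b = 1/(4\epsilon)$, so that $\beta = 2b > 0$. By (\ref{sigma2}) and (\ref{ellRic}),
\begin{align*}
2 \sigma_2(A) = \frac{1}{12} R^2 - |E|^2 \geq \delta R^2, \qquad \ell_b(A) = \frac{1}{2} R - (1+2b) \rho_{\min} \leq - \epsilon R.
\end{align*}
Thus, where $R > 0$, the tensor $A/J$ stays in a compact subset of $\cU_b$, and Theorem \ref{Thm1} applies.
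\end{proof}

\subsection{The proof of Corollary \ref{Cor1}}
The hypotheses pass to the universal cover. If $R > 0$ somewhere, the universal cover is therefore compact, which proves $(i)$.

For $(ii)$, suppose that $Ric + \nabla^2 \psi = \lambda g$ with $\lambda \leq 0$. If $g$ is not Ricci-flat, then $M$ is compact. Taking the trace and integrating gives $\int R = n \lambda \, Vol(g) \leq 0$. Since $Ric \geq 0$, this forces $Ric \equiv 0$, a contradiction. \qed

\end{document}
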